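\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}

\title{Local regularity and almost everywhere smoothness\\ for fractional mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
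A local regularity theorem is proved for weak solutions of fractional mean curvature flow in $\R^n$, for all $n\ge2$ and all orders $s\in(0,1)$. If the moving set stays in $\{X_n\le\eps_0\}$ inside the unit ball during $-1<t<0$, and contains the origin at time $0$, then near the origin its boundary is a single spatially smooth graph. No graphicality, minimality or multiplicity assumption is made. As an application, every weak flow is regular on a dense open part of its interface, and every weak flow of locally finite area is regular almost everywhere. The latter covers almost every level set of a Lipschitz viscosity solution, and the flows of mean convex and of star-shaped sets through their singularities. The main estimate comes from a nonlinear version of the coupling of jump processes in which short jumps are reflected and all others are synchronous.

\medskip\noindent\emph{Keywords:} coupling by reflection; fractional mean curvature flow; level set flow; partial regularity; symmetric stable process
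\end{abstract}

\section{Introduction}

Let $n=d+1\ge2$, $s\in(0,1)$ and $\alpha=1+s$. We study sets $F_t\subset\R^n$ whose boundary moves with outward normal velocity
\begin{equation}\label{flow}
V_{F_t}(X)=\mathrm{p.v.}\int(\chi_{F_t}-\chi_{F_t^c})(X+Z)\,k(Z)\dd Z,\qquad k(Z)=|Z|^{-n-s}.
\end{equation}
This is the fractional mean curvature flow \cite{CS,Imb}. It is invariant under rigid motions and under the scaling $(X,t)\mapsto(rX,r^\alpha t)$. Singularities form even in the plane \cite{CSV}, so a notion of weak solution is needed.

Write $X=(x,\xi)\in\R^d\times\R$. Open balls of $\R^d$ and $\R^n$ are denoted by $B_r$ and $\B_r$, and $\cC_r=B_r\times(-r,r)$. If a set $E$ misses a ball $\B$ of radius $R$ and $X\in\partial\B$, then
\begin{equation}\label{ball}
V_E(X)=c_0R^{-s}-2\int_{(E\cup\B)^c}k(Z-X)\dd Z\in[-\infty,c_0R^{-s}],
\end{equation}
where $c_0=c_0(n,s)>0$. Let $I$ be an open interval. A relatively closed set $F\subset\R^n\times I$, with time slices $F_t$, is a \emph{subsolution} if
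\begin{itemize}
\item[(S1)] each point of $F$ is a limit of points of $F$ at strictly earlier times;
\item[(S2)] whenever $\varphi$ is $C^2$ in space and $C^1$ in time, $\varphi|_F$ has a local maximum at $(X,t)$ and $\nabla\varphi(X,t)\ne0$, we have $\partial_t\varphi+|\nabla\varphi|V_{F_t}(X)\ge0$ at that point.
\end{itemize}
Here and below $\nabla$ is the spatial gradient. A \emph{weak flow} is a pair $(F,G)$ of subsolutions such that $F\cup G=\R^n\times I$ and the \emph{interface} $\Gamma=F\cap G$ is Lebesgue null. The two phases play symmetric roles.

Weak flows come from the level set method, from which we use the following facts \cite{Imb,CMP}. For a compactly supported Lipschitz function $u_0$, the level set equation of \eqref{flow} has a unique continuous viscosity solution $u$, with the same spatial Lipschitz constant as $u_0$. The indicators of $\{u\ge c\}$ and $\{u\le c\}$ are viscosity subsolutions, so these sets satisfy (S1) and (S2) on $(0,\infty)$. For $c>0$, the set $K_t=\{u(\cdot,t)\ge c\}$ depends only on $K=\{u_0\ge c\}$ and is called its level set flow. The maps $K\mapsto K_t$ form a monotone semigroup with the invariances of \eqref{flow}.

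For stationary sets that minimize the $s$-perimeter, the basic regularity result is the following.

\begin{theorem}[\cite{CRS,BFV}]\label{known}
There is $\eps>0$ such that, if $E$ minimizes the $s$-perimeter in $\B_1$ and $\{\xi\le-\eps\}\cap\B_1\subset E\cap\B_1\subset\{\xi\le\eps\}$, then $\partial E\cap\B_{1/2}$ is a smooth graph.
\end{theorem}

Gradient estimates for stationary graphs are given in \cite{CC,Xu}. For classical mean curvature flow, Brakke \cite{Bra} proved local and almost everywhere regularity under a unit density hypothesis, and Evans and Spruck \cite{ES} verified this hypothesis for almost every level set. Much less is known for \eqref{flow}. Classical solutions exist for a short time \cite{JL} (see \cite{FZ} for capillary boundary conditions), and sufficiently regular entire Lipschitz graphs stay regular \cite{CN2}. The closest earlier result is due to Cameron \cite{Cam}: a set at bounded distance from an entire Lipschitz subgraph becomes a Lipschitz subgraph in finite time. Its hypothesis is global, and its conclusion is Lipschitz regularity. As far as we know, neither a parabolic counterpart of Theorem~\ref{known} nor a partial regularity theorem has been available for weak solutions of \eqref{flow}. We prove both.

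\begin{theorem}\label{main}
There are positive constants $\eps_0,r_0,C_0,C_1,\dots$, depending only on $n$ and $s$, with the following property. Let $(F,G)$ be a weak flow on $(-1,1)$ such that
\begin{equation}\label{onesided}
(0,0)\in F,\qquad F_t\cap\B_1\subset\{\xi\le\eps_0\}\quad\text{for }-1<t<0.
\end{equation}
Then, in $\cC_{r_0}\times(-r_0^\alpha,r_0^\alpha)$, we have $F=\{\xi\le f(x,t)\}$ and $G=\{\xi\ge f(x,t)\}$. The function $f$ takes values in $(-r_0,r_0)$, is Lipschitz in $t$, satisfies $|\nabla^mf|\le C_m$ for every $m$, and solves
\begin{equation}\label{strong}
\partial_tf=\sqrt{1+|\nabla f|^2}\;V_{F_t}(x,f(x,t))\qquad\text{for a.e. }t.
\end{equation}
\end{theorem}

Only one phase is constrained in \eqref{onesided}. The analogous statement for classical mean curvature flow is false, as the region between the two sheets of a small catenoid shows.

Call a point of $\Gamma$ \emph{regular} if, after a translation, a rotation and a scaling which take it to the origin, the conclusion of Theorem~\ref{main} holds. Let $\Sigma$ be the set of all other points of $\Gamma$. Denote by $\cP$ the Hausdorff measure of dimension $d+\alpha$ for the metric $|X-X'|+|t-t'|^{1/\alpha}$; this is the dimension of a smooth interface. A weak flow has \emph{locally finite area} if, for every $R$, the classical perimeter of $F_t$ in $\B_R$ is locally integrable in $t$.

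\begin{theorem}\label{partial}
Let $(F,G)$ be a weak flow.
\begin{itemize}
\item[(i)] The regular points form a relatively open and dense subset of $\Gamma$.
\item[(ii)] If the flow has locally finite area, then $\cP(\Sigma)=0$. In particular, $\mathcal H^{n-1}(\Sigma_t)=0$ for almost every $t$.
\end{itemize}
\end{theorem}

Part (ii) is the analogue of Brakke's theorem, with no unit density hypothesis. Its scope is shown by the next example.

\begin{example}\label{ex}
(a) Let $K$ be any compact set, let $F=\{(X,t):t>0,\ X\in K_t\}$, and let $G$ be the relative closure of the complement of $F$. Then $(F,G)$ is a weak flow. Thus Theorems~\ref{main} and \ref{partial}(i) apply even in the presence of fattening, which does occur \cite{CDNV}.

(b) For almost every $c$, the pair $(\{u\ge c\},\{u\le c\})$ is a weak flow of locally finite area. Hence almost every level set of $u$ is, at almost every time, a smooth hypersurface outside a closed $\mathcal H^{n-1}$-null set.

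(c) The flow in (a) has locally finite area if $K$ is a $C^2$ domain with $V_K<0$ on $\partial K$. The same holds if $K=\{\phi\le1\}$, where $\phi$ is Lipschitz, positively $1$-homogeneous and positive away from $0$. These flows are therefore regular almost everywhere, through all their singularities.
\end{example}

We do not know whether the flow in (a) has locally finite area for every smooth $K$.

Our main tool is the coupling that Wang \cite{Wang} used to prove Wasserstein contraction for L\'evy-driven SDEs. The linearization of \eqref{flow} at a hyperplane is generated by the symmetric $\alpha$-stable process in $\R^d$, and we show that the coupling can be carried out for the nonlinear operator itself. Section~\ref{s2} constructs it and collects the facts about weak flows needed to apply it. Section~\ref{s3} contains the key estimates, which lead from flatness to a Lipschitz graph and then to smoothness, followed by the proofs of the results above. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $s$.

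\section{Coupling operator and barriers for weak flows}\label{s2}

\subsection{Reflected and synchronous jumps}

Put $\delta_zf(x)=f(x+z)-f(x)$ and
\[
\Theta(\tau)=2\int_0^\tau(1+v^2)^{-(n+s)/2}\dd v .
\]
This function is odd, and $0<\Theta'\le\Theta'(0)=2$. Define
\[
\cI_\ell f(x)=\int_{\ell<|z|<1}\Theta\Big(\frac{\delta_zf(x)}{|z|}\Big)\frac{\mathrm dz}{|z|^{d+s}},\qquad
T_E(X)=\int_{\cC_1^c}(\chi_E-\chi_{E^c})(X+Z)k(Z)\dd Z,
\]
and $\cI f=\lim_{\ell\to0}\cI_\ell f$. Since $k\chi_{\cC_1^c}$ has bounded variation, $T_E$ is bounded and Lipschitz, uniformly in $E$.

Suppose that $X=(x,f(x))$, that $|\delta_zf(x)|<1$ for $|z|<1$, and that $E$ is the subgraph of $f$ in $X+\cC_1$. Integration in the vertical variable gives
\begin{equation}\label{split}
V_E(X)=\cI f(x)+T_E(X).
\end{equation}
We use this when $f$ is touched at $x$ by a $C^2$ function, or is $C^{1,\beta}$ near $x$ with $\beta>s$. In both cases, subtracting the tangent half-space shows that the principal value does not depend on the symmetric neighbourhoods removed. The same subtraction gives
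\begin{equation}\label{tiny}
\cI f(x)\le\cI_\ell f(x)+CK\ell^{1-s}\qquad\text{if }\delta_zf(x)\le P\cdot z+K|z|^2\text{ for }|z|\le\ell .
\end{equation}

Let $\pi(\tau)=\max\{-6,\min\{\tau,6\}\}$, $c_*=\Theta'(6)$ and $\Theta_0=\Theta-c_*\pi$. Then $\Theta_0$ is nondecreasing and $2$-Lipschitz. Take two bounded Borel functions $f^\pm$, points $x,y$ with $0<r=|x-y|\le1$, and $0<\ell<r/4$. Set
\[
a(z)=\delta_zf^+(x),\qquad b(z)=\delta_zf^-(y),\qquad z^*=z-\frac{2\,z\cdot(x-y)}{r^2}(x-y).
\]
The coupling operator is
\begin{align*}
\widetilde\cI_\ell(x,y)={}&c_*\int_{\ell<|z|\le r/4}\Big[\pi\Big(\frac{a(z)}{|z|}\Big)-\pi\Big(\frac{b(z^*)}{|z|}\Big)\Big]\frac{\mathrm dz}{|z|^{d+s}}\\
&+\int_{\ell<|z|\le r/4}\Big[\Theta_0\Big(\frac{a(z)}{|z|}\Big)-\Theta_0\Big(\frac{b(z)}{|z|}\Big)\Big]\frac{\mathrm dz}{|z|^{d+s}}\\
&+\int_{r/4<|z|<1}\Big[\Theta\Big(\frac{a(z)}{|z|}\Big)-\Theta\Big(\frac{b(z)}{|z|}\Big)\Big]\frac{\mathrm dz}{|z|^{d+s}}.
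\end{align*}

\begin{proposition}\label{coupling}
We have $\widetilde\cI_\ell(x,y)=\cI_\ell f^+(x)-\cI_\ell f^-(y)$. Suppose that $a-b\le\cE$ on $B_1$ for some function $\cE\ge0$, and that for $|z|\le r/4$
\[
a(z)\le2|z|,\qquad b(z)\ge-2|z|,\qquad a(z)-b(z^*)\le\Delta(z),\qquad\Delta(z)\ge-4|z|.
\]
Then
\[
\widetilde\cI_\ell(x,y)\le c_*\int_{\ell<|z|\le r/4}\frac{\Delta(z)}{|z|^{d+\alpha}}\dd z+2\int_{\ell<|z|<1}\frac{\cE(z)}{|z|^{d+\alpha}}\dd z.
\]
\end{proposition}

\begin{proof}
The identity holds because $z\mapsto z^*$ is orthogonal. The second and third brackets are at most $2\cE(z)/|z|$. If $a(z)\ge-6|z|$ and $b(z^*)\le6|z|$, the first bracket equals $(a(z)-b(z^*))/|z|$. Otherwise it is at most $-4$. In either case it is at most $\Delta(z)/|z|$.
\end{proof}

\begin{remark}
(1) In \cite{Wang}, a rotationally invariant stable part is split off the L\'evy measure. Its jumps shorter than a fixed fraction of $|x-y|$ are reflected, all other jumps are synchronous, and the result is tested on a concave function of $|x-y|$. Here $c_*\pi$ plays the role of that stable part. In analytic terms such arguments belong to the Ishii--Lions method \cite{IL,BCI}. We also borrow from \cite{BT} the use of a localization that vanishes to high order.

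(2) Reflection gives nothing when $x=y$, so it cannot show that a flat interface has only one sheet. For this we use a modulus of continuity that is positive at the origin and closes up in time, together with the fact that the space between two sheets is filled by the two phases. This follows ideas of Kiselev \cite{Kis} and Cameron \cite{Cam}. The new points are that the estimate is local, and that it is linear in the distance to an arbitrarily tilted and vertically moving plane. These properties allow it to be used at all smaller scales.
\end{remark}

\subsection{Maxima along weak flows}

For an upper semicontinuous function $m$ on an open interval, let $D^+m(t)$ be the set of derivatives at $t$ of $C^1$ functions touching $m$ from above at $t$. It contains $m'(t)$ when this exists. If $h$ is bounded and measurable, then
\begin{equation}\label{ode}
\sup D^+m(t)\le h(t)\ \text{ for all }t\quad\Longrightarrow\quad m(t_2)-m(t_1)\le\int_{t_1}^{t_2}h\dd t\quad(t_1<t_2).
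\end{equation}
Indeed, $m(t)-t\sup h$ is a viscosity subsolution of $v'\le0$, hence nonincreasing. So $m$ is differentiable almost everywhere and its increments are at most $\int m'$.

\begin{lemma}\label{twopoint}
Let $F,G$ be subsolutions and let $\Phi(X',Y',t')$ be $C^2$. Suppose that $\Phi(X',Y',t')\le m(t')$ for all $X'\in F_{t'}$, $Y'\in G_{t'}$ with $(X',Y',t')$ near $(X,Y,t)$, with equality at $X\in F_t$, $Y\in G_t$. If $\nabla_X\Phi$ and $\nabla_Y\Phi$ do not vanish there, then every $\lambda\in D^+m(t)$ satisfies
\[
\lambda\le\partial_t\Phi+|\nabla_X\Phi|V_{F_t}(X)+|\nabla_Y\Phi|V_{G_t}(Y).
\]
\end{lemma}

\begin{proof}
We may assume $m\in C^1$. Maximize
\[
\Phi(X',Y',t')-m(t')-|X'-X|^4-|Y'-Y|^4-(t'-t)^2-j(t'-t'')^2
\]
over $(X',t')\in F$ and $(Y',t'')\in G$ in small closed neighbourhoods of $(X,t)$ and $(Y,t)$. The maximizers converge to these points as $j\to\infty$. Apply (S2) to $F$ and to $G$ and add. The terms $2j(t'-t'')$ cancel.

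It remains to check upper semicontinuity of the velocities. At the maximizers the slices have exterior tangent balls of a fixed radius. So the part of \eqref{flow} over $|Z|<\ell$ is at most a constant times $\ell^{1-s}$, uniformly in $j$. The part over $|Z|>\ell$ is upper semicontinuous by Fatou's lemma, since $F$ and $G$ are closed. Let $j\to\infty$ and then $\ell\to0$.
\end{proof}

\begin{lemma}\label{distance}
If $F$ is a subsolution and $\varrho(t)=\dist(X_0,F_t)$, then $\varrho(t)^\alpha+\alpha c_0t$ is nondecreasing.
\end{lemma}

\begin{proof}
Fix $R>0$ and put $m=-\min\{\varrho,R\}^\alpha$, which is upper semicontinuous. Suppose that $0<\varrho(t)<R$, and let $X\in F_t$ be nearest to $X_0$. Then (S2), used with $-|X'-X_0|^\alpha$, gives
\begin{equation}\label{distder}
\sup D^+m(t)\le\alpha\varrho(t)^sV_{F_t}(X)\le\alpha c_0.
\end{equation}
If $\varrho(t)\ge R$, then $D^+m(t)\subset\{0\}$. By \eqref{ode}, $m-\alpha c_0t$ is nonincreasing on each component of the open set $\{\varrho>0\}$. By (S1), this extends to the right endpoint of the component, if that lies in $I$. Since $m\le0$ everywhere, the claim follows on letting $R\to\infty$.
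\end{proof}

The next lemma says that a phase of small volume disappears. It replaces the density estimates for minimizers in \cite{CRS}.

\begin{lemma}\label{clear}
Let $F$ be a subsolution on $I$.
\begin{itemize}
\item[(i)] Given $0<r<R$ and $\tau>0$, there is $\vartheta>0$ with the following property. If $J\subset I$ is an open interval of length $\tau$, and $|F_t\cap\B_R(X_*)|\le\vartheta$ on a subset of $J$ of measure at least $\tau/3$, then $F_t\cap\B_r(X_*)=\emptyset$ for some $t\in J$.
\item[(ii)] Given $\delta\in(0,1)$, there are $R,\vartheta>0$ with the following property. If $[-5,3]\subset I$, and $|F_t\cap\B_R(Re_n)|\le\vartheta$ on a subset of $(-5,-4)$ of measure at least $1/3$, then $F_t\cap\cC_{1/\delta}\subset\{\xi\le\delta\}$ for $|t|\le3$.
\end{itemize}
The constants do not depend on $F$.
\end{lemma}

\begin{proof}
(i) Let $\sigma=(R-r)/3$. Call $t$ favourable for $X_0$ if $X_0\notin F_t$ and the Hardy--Littlewood maximal function of $\chi_{F_t\cap\B_R(X_*)}$ is at most $\sqrt\vartheta$ at $X_0$. For small $\vartheta$, the weak type inequality and Fubini's theorem give a point $X_0\in\B_\sigma(X_*)$ whose favourable times in $J$ have measure at least $\tau/6$.

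If the conclusion fails, then $\varrho(t)=\dist(X_0,F_t)\le r+\sigma$ on $J$. Hence $\B_{(1+\sigma/R)\varrho(t)}(X_0)\subset\B_R(X_*)$. At a favourable time, $F_t$ fills at most a fraction $\sqrt\vartheta$ of the smaller ball. The integral of $k(\cdot-X)$ over the shell between the radii $\varrho$ and $(1+\sigma/R)\varrho$ is infinite when $|X-X_0|=\varrho$. By \eqref{ball} and scaling, a nearest point $X$ therefore satisfies $\varrho^sV_{F_t}(X)\le-N$, where $N\to\infty$ as $\vartheta\to0$. By \eqref{distder}, $(\varrho^\alpha)'\ge\alpha N$ at almost every favourable time. Lemma~\ref{distance} now gives $R^\alpha\ge\alpha N\tau/6-\alpha c_0\tau$, which is false for small $\vartheta$.

(ii) Choose $R$ so large that $(R-\delta/3)^\alpha-8\alpha c_0\ge(R-2\delta/3)^\alpha$ and $\B_{R-2\delta/3}(Re_n)\supset\cC_{1/\delta}\cap\{\xi>\delta\}$. Apply (i) with $r=R-\delta/3$, and then Lemma~\ref{distance}.
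\end{proof}

\section{Proofs}\label{s3}

\subsection{Key estimates}

Let $(F,G)$ be a weak flow such that
\begin{equation}\label{box}
F_t\cap\cC_5\subset\{\xi\le1/4\},\qquad G_t\cap\cC_5\subset\{\xi\ge-1/4\}\qquad(|t|<3).
\end{equation}
For $x\in B_5$, define the highest and lowest sheets by
\[
f^+(x,t)=\max\{\xi:(x,\xi)\in F_t\cap\cC_5\},\qquad f^-(x,t)=\min\{\xi:(x,\xi)\in G_t\cap\cC_5\}.
\]
Then $-1/4\le f^-\le f^+\le1/4$, and both $f^+$ and $-f^-$ are upper semicontinuous. Put $T(X,t)=T_{F_t}(X)$. Call $t$ \emph{good} if $|\Gamma_t|=0$. Almost every time is good, and at good times $T_{G_t}=-T(\cdot,t)$.

\begin{proposition}\label{lip}
There are $\Lambda,\eps_1>0$ with the following property. Assume \eqref{box}, and let $|p|\le1$ and $0<\eps\le\eps_1$. Suppose that, for $|t|<3$,
\begin{align}
f^+(x,t)-f^-(y,t)-p\cdot(x-y)&\le\eps\qquad(x,y\in B_5),\label{h1}\\
T\big((x,f^+(x,t)),t\big)-T\big((y,f^-(y,t)),t\big)&\le\eps\qquad(x,y\in B_4).\label{h2}
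\end{align}
Then $f^+=f^-=:f$ on $B_2\times(-2,2)$. There $f$ is continuous, Lipschitz in $x$, and $|\nabla f-p|\le\Lambda\eps$.
\end{proposition}

\begin{proof}
(1) \emph{The test function.} Define $\gamma>0$ and $\psi$ by
\[
2\gamma=\min\Big\{s,\frac{2(1-s)}3\Big\},\qquad\psi(0)=0,\qquad\psi'(r)=\frac12\Big(1+\frac1{1+r^\gamma}\Big).
\]
Then $1/2\le\psi'\le1$, $|\psi''(r)|\le1/r$, and $\psi''(r)\le-cr^{\gamma-1}$ on $(0,1]$.

Let $\kappa\in(0,1/4)$ be a dimensional constant, fixed in part (4). Let $N(h)=1+\omega(|h|)$, where $\omega$ is the convolution of the absolute value on $\R$ with an even mollifier supported in $(-\kappa,\kappa)$. For $\eta>0$ put
\[
g(x,t)=\eta+(|x|-2)_+^3+(-t-2)_+^3,\qquad\rho(x,y,t)=g\,N\Big(\frac{x-y}g\Big),\qquad\Psi=\psi(\rho).
\]
The function $gN(h/g)$ is at least $g+|h|$, with equality for $|h|\ge\kappa g$. It is $1$-Lipschitz in $h$ and $2$-Lipschitz in $g$, and its second derivatives are at most $C/(g+|h|)$. Also $|\nabla g|\le3g^{2/3}$.

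We shall choose $\Lambda$ large and then set $\eps_1=1/(16\Lambda)$. Put $L=\Lambda\eps\le1/16$ and
\[
\Phi(X,Y,t)=X_n-Y_n-p\cdot(x-y)-L\Psi(x,y,t),\qquad M(t)=\sup_{(F_t\cap\cC_5)\times(G_t\cap\cC_5)}\Phi .
\]
By \eqref{h1}, any admissible pair with $\Phi\ge0$ has $\rho\le2/\Lambda$. For large $\Lambda$ this forces $x,y\in B_3$ and $t>-5/2$. So $M_+$ is upper semicontinuous and vanishes for $t\le-5/2$.

When $M(t)>0$, the supremum is attained at some $X=(x,f^+(x,t))$, $Y=(y,f^-(y,t))$. Within distance $c\rho$ of this pair we have $|\nabla^2\Psi|\le C/\rho$. Thus $F_t$ and $G_t$ have exterior tangent balls of radius $c\rho$ at $X$ and $Y$, and
\begin{equation}\label{crude}
V_{F_t}(X)\le C\rho^{-s},\qquad V_{G_t}(Y)\le C\rho^{-s}.
\end{equation}
Since $\rho\ge\eta$, Lemma~\ref{twopoint} gives $\sup D^+M_+\le C_\eta$ at all times. We claim that
\begin{equation}\label{claim}
\sup D^+M_+(t)\le0\qquad\text{if $t$ is good and }0<M(t)\le L\eta .
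\end{equation}
Granting this, \eqref{ode} gives $M_+(t)\le C_\eta(L\eta)^{-1}\int_{-3}^tM_+$, so $M_+=0$. Letting $\eta\to0$, we get
\[
f^+(x,t)-f^-(y,t)-p\cdot(x-y)\le L|x-y|\qquad(x,y\in B_2,\ |t|<2),
\]
which proves the proposition.

(2) \emph{Error terms.} Fix $t$ as in \eqref{claim} and a maximizing pair, and drop $t$ from the notation. Write $h=x-y$, $r=|h|$, $g=g(x)$, $\rho=\rho(x,y)$ and $\Psi_0(h')=\psi(gN(h'/g))$. Recall that $\rho\le2/\Lambda$ is as small as we wish. Let $a,b$ be as in Proposition~\ref{coupling}. For $z,z'\in B_1$, maximality gives
\begin{equation}\label{max}
a(z)-b(z')\le p\cdot(z-z')+L\big[\Psi_0(h+z-z')-\Psi_0(h)\big]+\cE(z).
\end{equation}
Here $\cE(z)=CL(\rho^{2/3}|z|+|z|^2)$ accounts for the change from $g(x)$ to $g(x+z)$. In particular $a-b\le\cE$. Moreover, $\cE(z)\le L|z|$ for $|z|\le4\rho$.

Take $\ell=\rho^{5/3}$. Then
\begin{equation}\label{errors}
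\frac{L\ell^{1-s}}\rho+\int_{\ell<|z|<1}\frac{\cE(z)}{|z|^{d+\alpha}}\dd z\le CL\big(\rho^{2(1-s)/3-s}+1\big)\le CL\rho^{2\gamma-s}.
\end{equation}
Let $S=\{(w,\xi):|w-x|<2\rho,\ f^-(w)\le\xi\le f^+(w)\}$. In $\cC_5$, the set $F_t$ lies in the subgraph of $f^+$, and $G_t$ lies in the supergraph of $f^-$. So \eqref{split}, \eqref{tiny}, \eqref{h2} and \eqref{errors} yield
\begin{equation}\label{sum}
V_{F_t}(X)+V_{G_t}(Y)\le\cI_\ell f^+(x)-\cI_\ell f^-(y)-H+CL\rho^{2\gamma-s},
\end{equation}
where
\[
H=2\int_{S\setminus F_t}k(Z-X)\dd Z+2\int_{S\setminus G_t}k(Z-Y)\dd Z\ge0 .
\]

(3) \emph{The case $r\ge2\kappa g$.} Here $\rho=g+r\le Cr$, so $\ell\le r/8$. For $|z|\le r/4$, put $z_1=z\cdot h/r$. Then $|h+z-z^*|=r+2z_1\ge\kappa g$, and
\[
\Psi_0(h+z-z^*)-\Psi_0(h)=\psi(\rho+2z_1)-\psi(\rho)\le2\psi'(\rho)z_1-c\rho^{\gamma-1}z_1^2 .
\]
Let $\Delta(z)$ be the right-hand side of \eqref{max} with $z'=z^*$. Then $\Delta(z)\ge-4|z|$. Taking $z'=0$, and then $z=0$, in \eqref{max} gives $a(z)\le2|z|$ and $b(z)\ge-2|z|$. Proposition~\ref{coupling} applies. The terms of $\Delta$ that are linear in $z$ integrate to zero, so by \eqref{errors}
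\[
\cI_\ell f^+(x)-\cI_\ell f^-(y)\le-cL\rho^{\gamma-1}r^{1-s}+CL\rho^{2\gamma-s}.
\]
With \eqref{sum}, this gives
\begin{equation}\label{gain}
V_{F_t}(X)+V_{G_t}(Y)\le-cL\rho^{\gamma-s}+CL\rho^{2\gamma-s}.
\end{equation}

(4) \emph{The case $r<2\kappa g$.} Now all jumps are synchronous. Put $\tilde f^\pm(w)=f^\pm(w)-p\cdot w$. Since $0<M(t)\le L\eta$,
\[
L\rho/2\le\tilde f^+(x)-\tilde f^-(y)\le2L\rho .
\]
Together with \eqref{max} and $f^-\le f^+$, this shows that
\begin{equation}\label{osc}
|\tilde f^\pm(w)-\tilde f^-(y)|\le8L\rho\qquad(|w-x|\le3\rho).
\end{equation}
Let $\Omega=\{\rho<|z|<2\rho\}$ and $D=b-a+\cE\ge0$. Then
\[
D(z)+(f^+-f^-)(x+z)\ge L\rho/2-\big[\tilde f^-(x+z)-\tilde f^-(y+z)\big].
\]
The symmetric difference of $x+\Omega$ and $y+\Omega$ has measure at most $C(d)\kappa|\Omega|$. Fix $\kappa$ with $8C(d)\kappa\le1/4$. Integrating and using \eqref{osc}, we obtain
\begin{equation}\label{either}
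\int_\Omega D+\int_{x+\Omega}(f^+-f^-)\ge\frac14L\rho|\Omega|.
\end{equation}

On $\Omega$, \eqref{osc} shows that $|a|$ and $|b+\cE|$ are at most $3|z|$. Therefore
\[
\Theta(a/|z|)-\Theta(b/|z|)\le(2\cE-c_*D)/|z|\quad\text{on }\Omega .
\]
Elsewhere this difference is at most $2\cE/|z|$. Since $t$ is good, the sets $S\setminus F_t$ and $S\setminus G_t$ cover almost all of $S$. By \eqref{osc}, $S$ lies within distance $C\rho$ of both $X$ and $Y$. Hence $H\ge c\rho^{-d-\alpha}\int_{x+\Omega}(f^+-f^-)$. By \eqref{errors} and \eqref{either}, the right-hand side of \eqref{sum} is at most $-cL\rho^{-s}+CL\rho^{2\gamma-s}$. So \eqref{gain} holds in this case too.

(5) \emph{Conclusion.} The numbers $|\nabla_X\Phi|$ and $|\nabla_Y\Phi|$ lie in $[1,3]$ and differ by at most $CL\rho^{2/3}$. Also $\partial_t\Phi\le CL$. By Lemma~\ref{twopoint}, \eqref{crude} and \eqref{gain},
\[
\sup D^+M_+(t)\le-cL\rho^{\gamma-s}+CL\big(\rho^{2\gamma-s}+\rho^{2/3-s}+1\big)\le L\rho^{\gamma-s}(-c+C\rho^\gamma).
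\]
This is negative for large $\Lambda$, independently of $\eta$, and \eqref{claim} follows.
\end{proof}

We say that a weak flow is \emph{$\delta$-flat} if
\[
F_t\cap\cC_{1/\delta}\subset\{\xi\le\delta\},\qquad G_t\cap\cC_{1/\delta}\subset\{\xi\ge-\delta\}\qquad(|t|<3).
\]
Comparison with a half-space then gives $|T(X,t)|\le C\delta^s$ for $|x|<4$ and $|\xi|\le\delta$. For small $\delta$, Proposition~\ref{lip} with $p=0$ shows that over $B_2\times(-2,2)$ the interface in $\cC_5$ is one graph, with
\begin{equation}\label{smalllip}
|f|\le\delta,\qquad|\nabla f|\le C\delta^s.
\end{equation}

Next we need a H\"older exponent for $\nabla f$ larger than $s$. We use a blow-up argument of the type introduced by Serra \cite{Ser}. Distant parts of the set contribute a velocity that need not be regular in time, and we remove it by a vertical translation. Fix $\beta\in(s,1)$, say $\beta=(1+s)/2$, and write
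\[
A(p)=\sqrt{1+|p|^2},\qquad Q_r=B_r\times(-r^\alpha,r^\alpha),\qquad\cL v(x)=2\,\mathrm{p.v.}\int_{\R^d}\frac{\delta_zv(x)}{|z|^{d+\alpha}}\dd z .
\]
Let $\cL_\ell$ be the part of $\cL$ over $\ell<|z|<1$.

\begin{proposition}\label{holder}
For small $\delta$, the height function of a $\delta$-flat weak flow satisfies
\[
|\nabla f(x,t)-\nabla f(x',t')|\le C\big(|x-x'|+|t-t'|^{1/\alpha}\big)^\beta
\]
on $B_{1/2}\times(-1/2,1/2)$. On this set $f$ is Lipschitz in $t$ and \eqref{strong} holds.
\end{proposition}

\begin{proof}
(1) \emph{Rescaling.} Suppose that the estimate fails. Then there are $1/j$-flat flows with heights $f_j$, and points $(x_j,t_j)\in B_{1/2}\times(-1/2,1/2)$, such that $\sup_rr^{-\beta}\omega_j(r)>j$. Here $\omega_j(r)$ is the essential oscillation of $\nabla f_j$ over the part of $(x_j,t_j)+Q_r$ lying in $B_2\times(-2,2)$.

Take a radius at which the quotient exceeds $j$, and maximize the quotient up to a factor $2$ over radii at least as large. This gives $r_j$ with
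\[
\eps_j:=\omega_j(r_j)\ge jr_j^\beta/2,\qquad\omega_j(Rr_j)\le2R^\beta\eps_j\quad(R\ge1).
\]
By \eqref{smalllip}, $\eps_j\to0$, and so $r_j\to0$.

Move the point of the graph over $(x_j,t_j)$ to the origin and dilate the flow parabolically by $1/r_j$. Let $\hat f_j$ be the new height, and let $\hat T_j(x,t)$ be the new function $T$ evaluated on the graph. There are vectors $p_j\to0$ with
\begin{equation}\label{growth}
|\nabla\hat f_j(x,t)-p_j|\le2\eps_j\big(1+|x|+|t|^{1/\alpha}\big)^\beta .
\end{equation}
In parts (1) and (2), $(x,t)$ ranges over an arbitrary bounded set, on which constants may depend. If $T_j$ refers to the flow before rescaling, at the corresponding point, then
\[
\hat T_j(x,t)=r_j^sT_j+\int_{1<|z|<1/r_j}\Theta\Big(\frac{\delta_z\hat f_j(x,t)}{|z|}\Big)\frac{\mathrm dz}{|z|^{d+s}} .
\]
So $\hat T_j\to0$ uniformly, by \eqref{smalllip}. Define
\[
q_j(t)=A(p_j)\int_0^t\hat T_j(0,t')\dd t',\qquad w_j=\frac{\hat f_j-p_j\cdot x-q_j}{\eps_j},\qquad\tau_j=\frac{\hat T_j(x,t)-\hat T_j(0,t)}{\eps_j}.
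\]
The functions $T_j$ are uniformly Lipschitz, and $r_j^{1+s}/\eps_j\to0$. Since $\beta<\alpha$, \eqref{growth} shows that the $\tau_j$ are uniformly Lipschitz in $x$ and that, uniformly,
\begin{equation}\label{tail}
\tau_j(x,t)=2\int_{1<|z|<1/r_j}\frac{\delta_zw_j(x,t)-\delta_zw_j(0,t)}{|z|^{d+\alpha}}\dd z+o(1).
\end{equation}
The integrand is bounded by $C|z|^{\beta-d-\alpha}$.

(2) \emph{The limit equation.} For small $\eta>0$, let
\[
w_j^\eta(x,t)=\max_{|y-x|\le1}\big\{w_j(y,t)-|x-y|^2/(2\eta)\big\}.
\]
Then $|w_j^\eta-w_j|\le C\eta$. A maximizer $y$ satisfies $|y-x|\le C\eta$ and $\delta_zw_j(y,t)\le\delta_zw_j^\eta(x,t)$. Fix $x$ and put $m=\eps_jw_j^\eta(x,\cdot)+q_j$. By (S2) and \eqref{split},
\[
\sup D^+m(t)\le A\big(p_j+\eps_j(y-x)/\eta\big)\big[\cI\hat f_j(y,t)+\hat T_j(y,t)\big].
\]
Use \eqref{tiny} for $|z|<\ell$. For $|z|>\ell$, expand $\Theta$ about $p_j\cdot z/|z|$; the term of order zero is odd in $z$. As $j\to\infty$ with $\ell,\eta$ fixed, the right-hand side is then at most
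\[
A(p_j)\hat T_j(0,t)+\eps_j\big[\cL_\ell w_j^\eta(x,t)+\tau_j(x,t)+C\eta+C\ell^{1-s}/\eta+o(1)\big].
\]
By \eqref{ode}, the inequality
\begin{equation}\label{approx}
\partial_tw_j^\eta\le\cL_\ell w_j^\eta+\tau_j+C\eta+C\ell^{1-s}/\eta+o(1)
\end{equation}
holds after integration over any bounded time interval. Almost every time is good, so the same argument for $G$ gives the reverse inequality for the inf-convolutions, with the signs of the errors reversed.

It follows that $|w_j(x,t)-w_j(x,t')|\le C\eta+C_\eta|t-t'|$. Since $w_j(0,0)=0$, a subsequence converges locally uniformly on $\R^d\times\R$ to a function $w$. Test \eqref{approx} and its counterpart against nonnegative test functions, and move $\cL_\ell$ onto the test function. Let $j\to\infty$, $\ell\to0$ and $\eta\to0$, in this order. By \eqref{tail}, in distributions,
\[
\partial_tw=\cL_0w+2\int_{|z|>1}\frac{\delta_zw(x,t)-\delta_zw(0,t)}{|z|^{d+\alpha}}\dd z .
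\]

(3) \emph{Contradiction.} For fixed $h$, the function $v=\delta_hw$ solves $\partial_tv=\cL v$, and $|v|\le C_h(1+|x|+|t|^{1/\alpha})^\beta$. As $\beta<1$, it is constant, by the Liouville theorem for the fractional heat equation (see \cite{FR}). Indeed, $v(t)=\mathrm e^{\tau\cL}v(t-\tau)$, so the gradient bound for the stable kernel gives $|\nabla v(x,t)|=O(\tau^{(\beta-1)/\alpha})$ as $\tau\to\infty$. Thus $w=p_*\cdot x+q(t)$.

Consequently $\tau_j\to0$ locally uniformly, by \eqref{tail}. Also $\hat f_j\to0$ locally uniformly. For large $j$, the rescaled flows therefore satisfy the hypotheses of Proposition~\ref{lip} with $p=p_j+\eps_jp_*$ and some $\eps=o(\eps_j)$. So the oscillation of $\nabla\hat f_j$ over $Q_1$ is $o(\eps_j)$. But it equals $\eps_j$. This proves the H\"older estimate.

(4) \emph{The equation.} Since $\beta>s$, the right-hand side of \eqref{strong} is well defined. On compact subsets of $B_{1/2}\times(-1/2,1/2)$ it is bounded, and continuous in $x$ uniformly in $t$. Parts (1)--(3) apply unchanged with $3/4$ in place of $1/2$, so these properties hold on the whole set. Apply (S2) and \eqref{ode} to the sup- and inf-convolutions of $f$ itself, and let $\eta\to0$. This gives \eqref{strong} in time-integrated form.
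\end{proof}

For higher derivatives we use the parameter trick of Angenent \cite{Ang}, localized as in \cite{EPS}.

\begin{proposition}\label{smooth}
There is $\delta_0>0$ such that the height function of a $\delta_0$-flat weak flow satisfies $|\nabla^mf|\le C(m,n,s)$ on $B_{1/10}\times(-1/10,1/10)$, for all $m$.
\end{proposition}

\begin{proof}
Consider a $\delta$-flat flow, and let $\theta=(s+\beta)/2$. Let $\mathbb X$ and $\mathbb Y$ be the spaces of Borel functions on $\R^d\times[-1,1]$ with norms $\sup_t\|\cdot\|_{C^{1,\theta}}$ and $\sup_t\|\cdot\|_{C^{0,\theta-s}}$. By the Schauder estimate for the fractional heat equation \cite{MP}, the operator
\[
\mathcal Dh(t)=\int_{-1}^t\mathrm e^{(t-t')\cL}h(t')\dd t'
\]
is bounded from $\mathbb Y$ to $\mathbb X$.

(1) \emph{Localization.} Write $U_r=B_r\times(-r,r)$ for cylinders in the variables $(x,t)$. Let $v_0$ be the product of $f$ and a fixed cutoff which is supported in $U_{1/2}$ and equals $1$ on $U_{1/4}$. By \eqref{smalllip}, Proposition~\ref{holder} and interpolation, $\|v_0\|_{\mathbb X}\to0$ as $\delta\to0$, uniformly over the flows.

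Let $\cV v$ be the velocity of the entire subgraph of $v$. It is given by the integral defining $\cI v$, taken over all of $\R^d$. Let $E_t$ be the subgraph of $v_0(\cdot,t)$. Take a cutoff $\zeta_1$ supported in $U_{1/5}$ and equal to $1$ on $U_{1/8}$, and put
\[
W(X,t)=2\zeta_1(x,t)\int(\chi_{F_t}-\chi_{E_t})(Z)k(Z-X)\dd Z\qquad(|\xi|\le1/8).
\]
For $|t|<1/4$, the sets $F_t$ and $E_t$ agree in $\cC_{1/4}$ and in $\cC_{1/\delta}\cap\{|\xi|>\delta\}$. Hence $|\nabla^mW|\le C(m)\delta^s$ for all $m\ge0$. On $U_{1/8}$, equation \eqref{strong} reads
\begin{equation}\label{local}
\partial_tv_0=A(\nabla v_0)\big[\cV v_0+W(x,v_0,t)\big].
\end{equation}

Fix $\zeta\in C_c^\infty(U_{1/8})$ with $\zeta=1$ on $U_{1/10}$. For small $y\in\R^d$, let $\Xi(x)=x+\zeta(x,t)y$. For small $v\in\mathbb X$, write $\bar v=v\circ\Xi^{-1}$ and define
\[
\cN(v,y)=\Big(A(\nabla\bar v)\big[\cV\bar v+W(\cdot,\bar v,t)\big]\Big)\circ\Xi+\partial_t\zeta\;y\cdot(\nabla\bar v)\circ\Xi .
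\]

(2) \emph{Smoothness of $\cN$.} Let $\mathbb A$ be the Banach algebra of Borel functions $a(x,r,\omega,t)$, with $r\ge0$ and $\omega\in S^{d-1}$, that are bounded and $\theta$-H\"older in $(x,r)$, uniformly in $(\omega,t)$. Set
\[
\mathsf Dv=\int_0^1\omega\cdot\nabla v(x+\tau r\omega)\dd\tau,\qquad
\mathsf Pa(x)=\int_{S^{d-1}}\int_0^\infty\frac{a(x,r,\omega)-a(x,0,\omega)}{r^{1+s}}\dd r\dd\omega .
\]
Clearly $\mathsf D:\mathbb X\to\mathbb A$ is bounded. So is $\mathsf P:\mathbb A\to\mathbb Y$, because the numerator is $O(\min\{r,1\}^\theta)$ and its increment between $x$ and $x'$ is $O(\min\{r,|x-x'|\}^\theta)$. Changing variables gives
\[
(\cV\bar v)\circ\Xi=\mathsf P\Big[\Theta\Big(\frac{\mathsf Dv}{|\mathsf D\Xi|}\Big)|\mathsf D\Xi|^{-d-s}\det\nabla\Xi(x+r\omega)\Big].
\]
To justify the principal value, note that the bracket is odd in $\omega$ at $r=0$. Moreover, $\{|\delta_z\Xi(x)|>\ell\}$ differs from the symmetric set $\{|\nabla\Xi(x)z|>\ell\}$ by a set that contributes $O(\ell^{1-s})$.

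We also have $(\nabla\bar v)\circ\Xi=(\nabla\Xi)^{-\mathsf T}\nabla v$. Composition with a smooth function is a smooth operation on H\"older algebras. Therefore $\cN$ is $C^\infty$ from a fixed neighbourhood of $0$ in $\mathbb X\times\R^d$ to $\mathbb Y$, with bounds independent of the flow. Furthermore, $\|\partial_v\cN(0,0)-\cL\|\le C\delta^s$.

(3) \emph{The fixed point.} For small $\delta$ and $y$, it follows that
\[
v\longmapsto v_0+\mathcal D\big[\cN(v,y)-\cN(v_0,0)-\cL(v-v_0)\big]
\]
is a $1/2$-contraction of a ball of fixed radius about $0$ in $\mathbb X$. Its fixed point is a smooth function of $y$, with derivatives bounded independently of the flow.

The function $v_y=v_0\circ\Xi$ lies in this ball and satisfies
\[
\partial_t(v_y-v_0)=\cN(v_y,y)-\cN(v_0,0).
\]
On $U_{1/8}$ this follows from \eqref{local} and the chain rule, and off the support of $\zeta$ both sides vanish. By Duhamel's formula, $v_y$ is the fixed point. Since $v_y(x,t)=f(x+y,t)$ on $U_{1/10}$, the proposition follows.
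\end{proof}

\subsection{Proofs of Theorems \ref{main} and \ref{partial} and Example \ref{ex}}

\begin{proof}[Proof of Theorem \ref{main}]
We show that \eqref{onesided} implies $\delta_0$-flatness at a smaller scale. The argument is a growth lemma in the spirit of \cite{Sil}.

Let $j$ be large and $\eps_0=1/(2j^2)$. After parabolic dilation by $2j$, we have $(0,0)\in F$ and $F_t\cap\cC_j\subset\{\xi\le1/j\}$ for $-6<t<0$. Let $R,\vartheta$ be given by Lemma~\ref{clear}(ii) for $\delta=\delta_0$.

Put $\phi(x)=\sqrt{1+|x|^2}-1$. Its first and second derivatives are bounded, so there is $C_*$ with $\cV(\sigma\phi)\le C_*\sigma$ for all $\sigma\in(0,1)$. Let $K=25C_*$, and for $-6<t<0$ define
\[
m(t)=\max\Big\{-K\sigma,\ \sup_{F_t\cap\cC_j}\big(\xi-\sigma\phi(x)\big)\Big\}\le1/j .
\]
Take $j$ large depending on $\sigma$. All points of $F_t\cap\cC_j$ with $\xi-\sigma\phi(x)\ge-K\sigma$ then lie in a bounded set independent of $\sigma$ and $j$. In particular, $m$ is upper semicontinuous.

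Suppose that $m(t)>-K\sigma$, and let $X$ be a maximizer. In $\cC_j$, the subgraph of $m(t)+\sigma\phi$ contains both $F_t$ and the set $S=\B_R(-Re_n)\cap\{\xi\le-K\sigma\}$. Hence
\[
V_{F_t}(X)\le C_*\sigma+Cj^{-s}-c_R|S\setminus F_t|\le2C_*\sigma-c_R|S\setminus F_t| .
\]
By (S2),
\begin{equation}\label{push}
\sup D^+m(t)\le4C_*\sigma-c_R|S\setminus F_t| .
\end{equation}
At all other times $D^+m(t)\subset\{0\}$. By (S1), $\limsup_{t\uparrow0}m(t)\ge0$, so \eqref{ode} gives $m\ge-24C_*\sigma$ on $(-6,0)$. Thus \eqref{push} holds throughout this interval. Integrating it, and using $|\Gamma|=0$, we find
\[
\int_{-5}^0|G_t\cap\B_R(-Re_n)|\dd t\le C_R(\sigma+1/j).
\]

Choose $\sigma$ and then $j$ so that the right-hand side is at most $\vartheta/2$, and so that $|\B_R(Re_n)\cap\{\xi\le1/j\}|\le\vartheta$. Then Lemma~\ref{clear}(ii) applies both to $F$ and to the reflection of $G$ in $\{\xi=0\}$. The dilated flow is therefore $\delta_0$-flat. Propositions~\ref{lip}, \ref{holder} and \ref{smooth} give the theorem, with $r_0=1/(20j)$.
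\end{proof}

\begin{proof}[Proof of Theorem \ref{partial}]
(i) Near a regular point the interface is a graph that is $C^2$ in space and Lipschitz in time. Since $\alpha>1$, every nearby point of $\Gamma$ satisfies \eqref{onesided} at small scales. This proves openness.

Let $(X_1,t_1)\in\Gamma$. Arbitrarily near it there is $(X_0,t_0)\notin\Gamma$ with $t_0<t_1$ and $X_0\ne X_1$. By symmetry, assume $X_0\notin F_{t_0}$. Choose an increasing affine function $\varrho$ with
\[
0<\varrho(t_0)<\dist(X_0,F_{t_0}),\qquad\varrho(t_1)=|X_1-X_0| .
\]
There is a first time $t\in(t_0,t_1]$ at which $\overline{\B}_{\varrho(t)}(X_0)$ contains a point $X$ of $F_t$. The point $(X,t)$ is a limit of points outside $F$, so it lies in $\Gamma$. In $\B_r(X)\times(t-r^\alpha,t)$, the set $F$ lies on one side of the tangent plane to this ball at $X$, up to an error $O(r^2+r^\alpha)=o(r)$. By Theorem~\ref{main}, $(X,t)$ is regular. This proves density.

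(ii) Write $\nabla\chi_F=-\nu\mu$, where $|\nu|=1$ and $\mu=\mathcal H^d|_{\partial^*F_t}\dd t$ is a Radon measure. Let $\mathbf Q_r(X,t)=\B_r(X)\times(t-r^\alpha,t+r^\alpha)$. Covering by such cylinders shows that
\begin{equation}\label{slice}
\int^*\mathcal H^d(S_t)\dd t\le C\cP(S)
\end{equation}
for every set $S$. We use the following density theorem \cite[2.10.19]{Fed}. If $\mu'$ is a Radon measure, then $\limsup_{r\to0}r^{-d-\alpha}\mu'(\mathbf Q_r)$ is finite at $\cP$-almost every point, and it vanishes at $\cP$-almost every point of any $\mu'$-null Borel set.

We first show that at $\cP$-almost every $(X,t)$ there is a unit vector $e$ with
\begin{equation}\label{tilt}
\lim_{r\to0}r^{-d-\alpha}\int_{\mathbf Q_r(X,t)}|\nu-e|\dd\mu=0 .
\end{equation}
By Lusin's theorem, $\mu$ is concentrated on countably many compact sets $S_i$, on each of which $\nu$ is continuous. At $\cP$-almost every point of $S_i$, the measure $\mu$ has finite upper density and its restriction to $S_i^c$ has density zero. There \eqref{tilt} holds with $e=\nu(X,t)$. At $\cP$-almost every point outside $\bigcup_iS_i$, the density of $\mu$ is zero, and any $e$ will do.

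It remains to prove that a point of $\Gamma$ satisfying \eqref{tilt} is regular. We may take it to be the origin, with $e=e_n$. Let $R,\vartheta$ be given by Lemma~\ref{clear}(ii) for $\delta=\eps_0$. There is $\sigma>0$ such that every set $E$ of finite perimeter in $\cC_{2R}$ with $\int_{\partial^*E\cap\cC_{2R}}|\nu_E-e_n|\le\sigma$ satisfies
\begin{equation}\label{alt}
|E\cap\B_R(Re_n)|\le\vartheta\qquad\text{or}\qquad|\B_R(-Re_n)\setminus E|\le\vartheta .
\end{equation}
Indeed, vertical slicing gives $\int_{\partial^*E\cap\cC_{2R}}\nu_E\cdot e_n\le|B_{2R}|$, so these sets have bounded perimeter. Any $L^1$ limit of their indicators as $\sigma\to0$ is independent of $x$ and nonincreasing in $\xi$. For such a limit, one of the two volumes in \eqref{alt} is zero.

By \eqref{tilt}, after a large enough dilation $E=F_t$ satisfies \eqref{alt} for at least two thirds of the times in $(-5,-4)$. One of the two alternatives then holds for at least one third of these times. After exchanging the phases and reflecting if necessary, it is the first. Lemma~\ref{clear}(ii) now yields \eqref{onesided}, and Theorem~\ref{main} shows that the point is regular. Hence $\cP(\Sigma)=0$, and the last assertion follows from \eqref{slice}.
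\end{proof}

\begin{proof}[Proof of Example \ref{ex}]
(a) Take $u_0=(1-\dist(\cdot,K))_+$. Then $F=\{u\ge1\}$, and $G$ is the closure of the increasing union of the subsolutions $G^j=\{u\le1-1/j\}$.

By Lemma~\ref{distance}, $\dist(X,G_{t'})^\alpha\le\alpha c_0(t-t')$ whenever $(X,t)\in G^j$ and $0<t'<t$. This inequality passes to the closure and gives (S1) for $G$. For (S2), make the local maximum strict and approximate it by local maxima over $G^j$. Since $G^j\subset G$, we can pass to the limit as in Lemma~\ref{twopoint}.

Fix $\tau>0$ with $\alpha c_0\tau<2^{-\alpha}$. Lemma~\ref{clear}(i), with radii $1/2$ and $1$, and Lemma~\ref{distance} show after scaling that
\[
\big|G^j\cap\big(\B_r(X)\times(t-\tau r^\alpha,t)\big)\big|\ge cr^{n+\alpha}\qquad\text{if }(X,t)\in G^j,\ \tau r^\alpha<t.
\]
As $G^j\subset F^c$, the set $F^c$ has positive lower parabolic density at every point of $G$. By Lebesgue's theorem, this density is zero at almost every point of $F$. Hence $|F\cap G|=0$.

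(b) The set $\{u=c\}$ is null for all but countably many $c$. By the coarea formula, the perimeter of $\{u(\cdot,t)\ge c\}$ in $\B_R$, integrated over $c\in\R$ and $0<t<t_1$, equals $\int_0^{t_1}\int_{\B_R}|\nabla u|<\infty$. So Theorem~\ref{partial} applies for almost every $c$.

(c) Let $K$ be $C^2$ with $V_K<0$ (see \cite{CN1} for mean convex flows). Nearby parallel sets have velocity at most $-\kappa$ for some $\kappa>0$. Comparison with them gives $K_h+\overline\B_{\kappa h}\subset K$ for small $h$. Monotonicity, translation invariance and the semigroup property then give $K_{t+h}+\overline\B_{\kappa h}\subset K_t$ for all $t,h\ge0$. So the arrival time $\tau(X)=\sup\{t:X\in K_t\}$, extended by zero outside $K$, is $1/\kappa$-Lipschitz, and $K_t=\{\tau\ge t\}$ for $t>0$. The time integral of the perimeter of $K_t$ equals $\int|\nabla\tau|$, which is finite.

In the star-shaped case, take $u_0=(2-\phi)_+$. By scaling, $\{u(\cdot,t)\ge2-a\}=aK_{t/a^\alpha}$ for $0<a<2$. By (b), almost all of these flows have locally finite area. Each is a dilation of the flow of $K$, which therefore has locally finite area too.
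\end{proof}

\end{document}
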